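\documentclass[11pt,a4paper]{report}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\MAF}{MAF}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}

\title{Aspherical manifolds and fibre bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\chapter*{Abstract}
Steimle's torsion obstructions decide whether a map $f\colon M\to B$ of closed
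manifolds is homotopic to a fibre bundle when $B=S^1$ and $\dim M\ge6$. We show
that no base of higher dimension has this property, and that over a surface it
fails even if $M$, $B$ and the homotopy fibre are closed aspherical manifolds
with vanishing Whitehead groups. This answers a question of Farrell, L\"uck and
Steimle. The new obstruction is detected by Steenrod squares. We also determine
how many circle factors remove it. For aspherical manifolds satisfying the
Farrell--Jones conjecture, with a manifold of dimension at least five as
homotopy fibre and $\dim B=b\ge2$, the map $M\times T^{b-1}\to B$ is homotopic
to a smooth fibre bundle. For every $b\ge2$ the exponent $b-1$ is optimal.

\medskip
\emph{Mathematics Subject Classification (2020):} 57R22, 55R10, 19J10, 57S17.

\chapter*{Introduction}

A map $f\colon M\to B$ of closed manifolds is said to \emph{fibre} if it is
homotopic to the projection of a fibre bundle. For $B=S^1$ and $\dim M\ge6$,
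Browder and Levine \cite{BrL} decided when this happens if the fibre is simply
connected, and Farrell \cite{Fa} did so in general. Steimle \cite{St1} extended
Farrell's obstructions to other bases. If the homotopy fibre is homotopy finite,
he defines $\theta(f)\in H^1(B;\Wh(\pi_1M))$. If $\theta(f)=0$, and either
$\chi(B)=0$ or the Whitehead group of the fibre maps trivially to that of $M$,
he defines $\tau(f)\in\Wh(\pi_1M)$. Both vanish for bundles, and he proves the
converse for $B=S^1$ and $\dim M\ge6$.

It is known that these two elements do not suffice in general, and fibering over
spheres was already studied by Casson \cite{Ca}. Later converses over general
bases concern weaker notions. Steimle \cite{St2} gave complete obstructions to
\emph{stable} fibering, where $M$ is replaced by $M\times D^N$ and the fibres
have boundary. Farrell, L\"uck and Steimle \cite{FLS2} obtained approximate
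fibrations and block bundles over many aspherical bases. If $M$ is aspherical
too, the Farrell--Jones conjecture makes the torsion obstructions vanish, and it
turns a fibration with high-dimensional manifold fibre into a block bundle
\cite{HLLR}. Whether anything then obstructs a genuine bundle is asked in
\cite[Question 12.4]{FLS1}.

We show that there is such an obstruction, already over surfaces. Let $B$ be any
closed manifold for which $H^2(B;\ZZ)\to H^2(B;\ZZ/2)$ is not zero, for example
any closed surface or any torus of dimension at least two. Theorem~\ref{thm:asph}
gives a smooth closed $M$ and a map $f\colon M\to B$ whose homotopy fibre is a
closed aspherical manifold, such that $\theta(f)$ and $\tau(f)$ vanish and $f$
fibres stably, but $f$ does not fibre, even topologically. The dimension of $M$
can be arbitrarily large, and over a nonorientable surface it can be six.

We then find the exact cost of restoring the converse. If $\dim B=b\ge2$ and $f$
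is a block bundle whose fibre has dimension at least five and vanishing Whitehead
group and lower $K$-groups, then $M\times T^{b-1}\to B$ fibres smoothly
(Theorem~\ref{thm:upper}). This covers the aspherical situation above. For every
$b\ge2$ there is an aspherical example for which $T^{b-2}$ is not enough
(Theorem~\ref{thm:lower}). Finally, if the fibre need not be aspherical, a
simpler argument shows that $\theta$ and $\tau$ are insufficient over
\emph{every} base of dimension at least two (Theorem~\ref{thm:all}). We do not
know whether aspherical examples exist over every aspherical base, and we do not
give a complete obstruction theory.

The idea behind the aspherical examples is the following. In a bundle of
manifolds, pass to the covering of the fibrewise square that belongs to the
diagonal. There the diagonal is disjoint from the graph of any deck transformation
$\gamma\ne1$, so its Thom class lifts to the complement of that graph, compatibly
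with Steenrod squares. If the monodromy inverts $\gamma$, we combine it with the
exchange of the two factors. The failure of compatibility can then be computed on
fixed sets. It is half the intersection number, modulo two, of the fixed sets of
two involutions with product $\gamma$. We construct an aspherical complex with
involution, homotopy equivalent to a manifold, in which these fixed sets are
disjoint but have homological intersection number two.

Several ingredients come from elsewhere. The reflection construction is due to
Davis \cite{Da}. In dimension three, linking numbers of lifted axes are the data
in Sakuma's invariant of strongly invertible knots \cite{Sa}. Homotopy involutions
of aspherical manifolds that are not realized by actions were found by Block and
Weinberger \cite{BW}. The passage to a mapping torus follows Cappell, Weinberger
and Yan \cite{CWY}; Bustamante \cite{Bu} recently combined it with localization
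for a different purpose. Our fixed sets have half the ambient dimension, in
contrast to those in Kremer's realization theorem for odd primes \cite{Kr}. That
circle factors kill concordance obstructions is a classical idea
\cite{BLR,Ha}, and Qin and Su \cite{QS} obtain bundles over tori after
multiplying with a torus. Our upper bound combines known classification theorems;
its point is the exponent, which the new obstruction shows to be sharp. The
preprints \cite{OA} announce failures of rigidity and realization for aspherical
four-manifolds. We do not use them, and our examples persist in high dimensions,
where the fibre is topologically rigid.

Chapter~\ref{ch:inv} constructs the involution, and Chapter~\ref{ch:tot} turns
its Borel construction into a smooth manifold. The obstruction is defined and
computed in Chapter~\ref{ch:kappa} and applied in Chapter~\ref{ch:asph}.
Chapter~\ref{ch:tori} treats products with tori, and Chapter~\ref{ch:all}
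arbitrary bases.

Throughout, $M$, $B$ and $Z$ are closed connected smooth manifolds. Unless stated
otherwise, a \emph{bundle} is a locally trivial bundle of closed topological
manifolds, and cohomology has coefficients in $\FF_2$. An \emph{FJ group} is a
group satisfying the full Farrell--Jones conjecture. This class contains the
CAT(0) groups and the $3$-manifold groups, and it is closed under subgroups,
finite products and overgroups of finite index. A torsion-free FJ group $\pi$ has
$\Wh(\pi\times\ZZ^j)=0$ for all $j\ge0$, and closed aspherical manifolds of
dimension at least five with such a group are topologically rigid; see \cite{Lu}.

\chapter{An aspherical complex with involution}\label{ch:inv}

Let $\Gamma=\langle a_0,a_1\mid a_0^2,a_1^2\rangle$, $\gamma=a_0a_1$ and
$C=\Gamma/\langle\gamma\rangle\cong\ZZ/2$. Fix $k\ge2$ and put $d=2k$. The aim of
this chapter is the following statement.

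\begin{prop}\label{prop:F}
There are a group $\Pi\supset\Gamma$, a subgroup $G$ of index two with
$G\cap\Gamma=\langle\gamma\rangle$, and a contractible polyhedron $\wt F$ on which
$\Pi$ acts properly and cocompactly and $G$ acts freely, with the following
properties. Write $F=\wt F/G$, let $\Phi_i\subset\wt F$ be the fixed set of $a_i$
and $G_i$ its centralizer in $G$, and put $Y_i=\wt F/G_i$.
\begin{enumerate}
\item $F$ is homotopy equivalent to a closed orientable topological $d$-manifold
$F'$, and $G$ is an FJ group.
\item The centralizer in $G$ of every nontrivial power of $\gamma$ is
$\langle\gamma\rangle$.
\item $\Phi_i$ is a contractible $k$-manifold, and $\Phi_i/G_i$ is closed and
orientable.
\item A generator of $H^k_c(Y_0;\ZZ)\cong\ZZ$ restricts to twice a generator of
$H^k_c(\Phi_1;\ZZ)$. The same holds with $0$ and $1$ exchanged.
\end{enumerate}
\end{prop}

To explain (iv), note that $G_0\cap G_1=1$ by (ii), so $\Phi_1$ embeds in $Y_0$
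as a subcomplex. By (i), (iii) and Poincar\'e duality, $H_c^*(Y_i)$ is a free
$H^*(Y_i)$-module on one generator of degree $k$, dual to $\Phi_i/G_i$.

\section{Equivariant surgery}

Let $\Gamma$ act on $\Sigma=\RR\times S^{2k-2}$, where
$S^{2k-2}\subset\RR^k\times\RR^{k-1}$, by $a_i(x,y,z)=(i-x,y,-z)$. The fixed set
of $a_i$ is a $(k-1)$-sphere $S_i$. Choose an invariant line
$\ell=\RR\times\{(y_0,0)\}$.

\begin{lem}\label{lem:P}
Equivariant surgery on $\Sigma$, away from $\ell$ and from all fixed sets, yields
a smooth $\Gamma$-manifold $\wt P$ with the integral homology of $S^{2k-2}$ in
which $S_0$ and $S_1$ have linking number $\pm2$.
\end{lem}

\begin{proof}
Near a point of $S_i$ choose coordinates
$(p,q,r)\in\RR^{k-1}\times\RR^{k-1}\times\RR$ with $a_i(p,q,r)=(p,-q,-r)$. Let
$\Delta$ be the round $k$-disc in the subspace $p=q$ with centre $(0,0,1)$ and
radius $2$. It meets $S_i$ transversally at the origin, and it meets
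$a_i\partial\Delta$ transversally at $(0,0,1)$ only. So $\partial\Delta$ has
linking number $\pm1$ both with $S_i$ and with $a_i\partial\Delta$. The mirror
image of $\partial\Delta$ under $p_1\mapsto-p_1$ has the opposite linking number
with its own translate. We orient it so that its linking number with $S_i$ is
the same as that of $\partial\Delta$.

Place one such disc at $S_0$, and a disc and a mirror image at $S_1$, in three
small balls which miss $\ell$ and have disjoint images in $\Sigma/\Gamma$. Join
them by thin bands along generic arcs avoiding $\ell$, the fixed sets, the
translates of the discs and their own translates. This gives an embedded
$k$-disc. Let $L$ be its boundary, framed by the disc. The spheres $gL$,
$g\in\Gamma$, are disjoint with self-linking zero, and the only nonzero linking
numbers are
\begin{gather*}
\lk(gL,ga_0L)=\pm1\quad(g\in\Gamma),\\
\lk(gL,S_0)=\pm1\quad(g=1,a_0),\qquad \lk(gL,S_1)=\pm2\quad(g=1,a_1).
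\end{gather*}

Attach $k$-handles to $\RR\times D^{2k-1}$ along all $gL$. Call the result
$\mathcal T$, and put $\wt P=\partial\mathcal T$. Then
$\mathcal T/\langle\gamma\rangle\simeq S^1\vee S^k\vee S^k$, and the group
$K=H_k(\mathcal T;\ZZ)$ has a basis $(e_g)_{g\in\Gamma}$ whose intersection
numbers are the linking numbers above. The form is unimodular over
$\ZZ[\gamma^{\pm1}]$, so $K\to H_k(\mathcal T,\wt P;\ZZ)$ is an isomorphism. By
duality the only other nonzero relative group is $H_{2k-1}\cong\ZZ$. This gives
the homology of $\wt P$.

The fixed discs $D_0,D_1\subset\RR\times D^{2k-1}$ are disjoint and bound $S_0$
and $S_1$. For suitable signs, $D_0\pm e_1\pm e_{a_0}$ is orthogonal to $K$, so it
is homologous relative to $S_0$ to a chain in $\wt P$. Hence the linking number
of $S_0$ and $S_1$ in $\wt P$ is, up to sign,
$(D_0\pm e_1\pm e_{a_0})\cdot D_1=\pm e_1\cdot D_1=\pm2$.
\end{proof}

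Put $P=\wt P/\langle\gamma\rangle$, a closed orientable $C$-manifold. Let $X$ be
the mapping cylinder of a piecewise linear $C$-map
$P\to S^1=\RR/\langle\gamma\rangle$ covered by a $\Gamma$-map $\wt P\to\RR$. The
fixed set of $a_i$ in $\wt X$ is the cone $N_i$ on $S_i$, a $k$-disc.

We use two theorems of Davis and Hillman \cite[Introduction]{DH}, valid in the
topological category for $n\ge4$.
\begin{itemize}
\item[(E)] A closed $(n-1)$-manifold with an infinite cyclic covering that has
the homology of $S^{n-2}$ bounds a compact manifold, homotopy equivalent to
$S^1$, which induces that covering.
\item[(U)] If two compact $n$-manifolds are homotopy equivalent to $S^1$, then a
homotopy equivalence between them which is a homeomorphism on the boundary is
homotopic to a homeomorphism relative to the boundary.
\end{itemize}
By (E) there are a compact manifold $X'$ with boundary $P$ and a homotopy
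equivalence $\varphi\colon X\to X'$ which is the identity on $P$. Using collars
we arrange $\varphi^{-1}(P)=P$. No action on $X'$ is given.

\section{The reflection construction}

Take the barycentric subdivision of a smooth $C$-invariant triangulation of $P$,
and colour each vertex by the dimension $j\in\{0,\dots,d-1\}$ of the simplex it
subdivides. Let $X_j\subset P$ be the union of the dual cells of the vertices of
colour $j$. These faces are $C$-invariant. Let $F$ be the result of doubling $X$
successively along $X_0,\dots,X_{d-1}$, and define $F'$ from $X'$ in the same
way. Then $F'$ is a closed orientable manifold, and $\varphi$ induces a homotopy
equivalence $F\to F'$.

Let $W$ be the right-angled Coxeter group of the lifted flag triangulation of
$\wt P$. By \cite{Da}, the universal covering of $F$ is the contractible space
$\wt F=(W\times\wt X)/\!\sim$, in which chambers are glued along the dual cells.
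The group $W\rtimes\Gamma$ acts on it properly and cocompactly. Let $\Pi$ be the
kernel of the colouring homomorphism $W\rtimes\Gamma\to(\ZZ/2)^d$. The group of
deck transformations is $G=\Pi\cap(W\rtimes\langle\gamma\rangle)$.

\begin{proof}[Proof of Proposition~\ref{prop:F}]
(i) It remains to treat $G$. Measure the height of vertices by the map
$\wt P\to\RR$, and choose $R$ larger than the height difference along any edge.
For an interval $I$, let $W_I$ be generated by the vertices with height in $I$.
Then $W\rtimes\langle\gamma\rangle$ is the HNN extension of $W_{[0,R+1)}$ along the
shift $W_{[0,R)}\cong W_{[1,R+1)}$. The Davis complexes of these two subgroups
are convex subcomplexes, and the shift is an isometry between them. So the
extension is a CAT(0) group \cite[II.11.21]{BH}, and $G$ is an FJ group.

(ii) If $w\gamma^j$ commutes with $\gamma^m$, where $w\in W$ and $m\ne0$, then the
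finite set of generators occurring in a reduced word for $w$ is invariant under
$\gamma^m$. It is therefore empty.

(iii) Let $W_i\subset W$ be generated by the vertices of $S_i$. The union
$W_iN_i$ is the reflection construction on the disc $N_i$, and so is a
contractible $k$-manifold. It is a component of $\Phi_i$, because only dual cells
of vertices of $S_i$ meet $N_i$. By Smith theory $\Phi_i$ is connected, so
$\Phi_i=W_iN_i$. Since $G$ acts freely, distinct involutions of $\Pi$ have
disjoint fixed sets. Hence $G_i$ is the stabilizer of $\Phi_i$, and $\Phi_i/G_i$
is its image in $F$. This is an iterated double of a disc, hence closed and
orientable.

(iv) We compute in the manifold $\wt F'$. The number in question is the
intersection number of the locally finite cycles $\varphi(\Phi_0)$ and
$\varphi(\Phi_1)$. They do not meet on the boundary of any chamber, as
$\Phi_0\cap\Phi_1=\emptyset$. Since $W_0\cap W_1=1$, they meet only in the base
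chamber $\wt X'$. This chamber is contractible, so the intersection number of
$\varphi(N_0)$ and $\varphi(N_1)$ is, up to sign, the linking number of their
boundaries in $\wt P$. Now apply Lemma~\ref{lem:P}.
\end{proof}

\chapter{The total space}\label{ch:tot}

A class $t\in H^1(Z)$ determines a double covering $\wh Z\to Z$. For a $C$-space
$T$ we write $T_Z=T\times_C\wh Z$. This chapter replaces $F_Z$ by a manifold for
which the known obstructions vanish.

\begin{prop}\label{prop:M}
Let $\dim B\ge2$, let $Z\to B$ be the identity or a smooth circle bundle, and let
$t\in H^1(Z)$. There are a closed smooth manifold $M$ and a homotopy equivalence
$M\to F_Z$ with the following properties, where $f\colon M\to B$ is the composite.
\begin{enumerate}
\item $M\to Z$ is homotopic to a topological block bundle with fibre $F'$.
\item $\theta(f)$ and $\tau(f)$ are defined and vanish.
\item For large $N$, the map $M\times D^N\to B$ is homotopic to a smooth bundle of
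compact manifolds.
\end{enumerate}
\end{prop}

\begin{proof}
Triangulate $Z$. By induction over its simplices we construct a block bundle $V$
with fibre $X'$ and boundary $P_Z$, together with a blockwise homotopy
equivalence $V\to X_Z$ which is the identity on $P_Z$. Suppose this has been done
over $\partial\sigma$. Trivializing $\wh Z$ over $\sigma$ and composing with
$\varphi$ gives a blockwise homotopy equivalence
$V|_{\partial\sigma}\to X'\times\partial\sigma$. By (U), applied face by face, it
is blockwise homotopic to a homeomorphism relative to $P\times\partial\sigma$. We
attach $X'\times\sigma$ by this homeomorphism and extend the map to $X_Z$ by the
homotopy.

Let $M$ be obtained by doubling $V$ successively along the faces $(X_j)_Z$. This
is a closed topological manifold, and it is a block bundle with fibre $F'$ which
is blockwise homotopy equivalent to $F_Z$. This proves (i), once we have smoothed
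$M$.

The line $\ell$ gives an invariant circle $S^1\subset P$, and
$(S^1)_Z\subset P_Z\subset V$ is a homotopy equivalence. So the identity of $V$ is
homotopic to a map into the smooth manifold $P_Z=\partial V$. Consequently the
stable tangent microbundle of $V$ has a vector bundle structure. The double of a
manifold $V$ along a face $V_0$ is the codimension-zero submanifold
$V\times\{0,1\}\cup V_0\times[0,1]$ of $\partial(V\times[0,1])$, so its stable
tangent microbundle is pulled back from $V$. By induction the same is true of
$M$. As $\dim M\ge6$, it follows that $M$ is smoothable \cite{KS}.

(ii) The fibre of $F_Z\to B$ is $F$ or $F_{S^1}$. Its fundamental group is a
torsion-free FJ group, so its Whitehead group vanishes. Thus $\theta(f)=0$ and
$\tau(f)$ is defined. Applying the sum formula over the simplices of $Z$ shows
that $M\to F_Z$ is simple, since each block has Whitehead group $\Wh(G)=0$.
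Applying it over the cells of $B$ shows that the simple structure of the
polyhedron $F_Z$ is the one constructed in \cite[Chapter 3]{St1}. Hence
$\tau(f)=0$.

(iii) Embed $F$ in a representation of $C$ and take a smooth invariant regular
neighbourhood $R$. Then $R_Z\to B$ is a smooth bundle of compact manifolds, and
$M\to R_Z$ is a simple homotopy equivalence, again by the sum formula. Replace
$R_Z$ by a high-dimensional disc bundle over it whose stable tangent bundle
corresponds to that of $M$. Stable thickenings of a simple homotopy type are
classified by their tangent bundles \cite{Wa}. So this disc bundle is
diffeomorphic to $M\times D^N$, compatibly with the homotopy equivalence.
\end{proof}

\chapter{The element $\kappa$}\label{ch:kappa}

We now derive the condition that a bundle structure imposes on $t$. Let $\Sq$
denote the total Steenrod square.

\begin{prop}\label{prop:obs}
Let $t\in H^1(Z)$ and $n\ge0$. If $F_Z\times T^n\to Z$ is fibre homotopy
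equivalent to a bundle, then there is a class $\beta\in H^n(Z)$ with
\begin{equation}\label{eq:obs}
\Sq\beta+(1+t)^{n+1}\beta=t^{n+2}(1+t)^n .
\end{equation}
For $n=0$ this implies $t^2=0$.
\end{prop}

For a locally compact finite-dimensional $C$-polyhedron $T$, put
$\HH^*(T)=\lim_NH^*_c(T_{\RP^N})$, and similarly for pairs. The limit is attained
in each degree. This is a module over $H^*_C(T)=H^*(T_{\RP^\infty})$, and it maps
to $H^*_c(T_Z)$ for every $(Z,t)$. By the localization theorem
\cite[Chapter VII]{Br}, the restriction $\HH^*(T)\to H^*_c(T^C)[t]$ is bijective
in all sufficiently high degrees.

\section{The graph of $\gamma$}

Define two $C$-spaces and a map between them by
\begin{gather*}
A=\wt F/\langle\gamma\rangle,\quad [x]\mapsto[a_1x];\qquad
Y=(\wt F\times\wt F)/G,\quad [x,y]\mapsto[a_0y,a_0x];\\
s\colon A\to Y,\quad [x]\mapsto[x,\gamma x].
\end{gather*}
The map $s$ is equivariant because $a_0\gamma=a_1$ and $\gamma a_1=a_0$. It is a
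closed embedding: the graphs of the elements of $G$ are disjoint and locally
finite, and the centralizer of $\gamma$ is $\langle\gamma\rangle$. We regard $A$
as a subspace of $Y$.

The fixed set of $A$ is $\Phi_0\sqcup\Phi_1$. The components of the fixed set of
$Y$ are the sets $\{[x,ex]\mid x\in\wt F\}$, where $e$ runs through the
involutions of $\Pi$ up to conjugation by $G$. We identify the component of $a_i$
with $Y_i$. Then $s$ maps $\Phi_1$ to $Y_0$ by $x\mapsto[x]$, and $\Phi_0$ to $Y_1$
by $x\mapsto[a_1x]$. Let $z\in H^k_c(\Phi_1)$ and $u_0\in H^k_c(Y_0)$ be the
generators.

\begin{lem}\label{lem:str}
\begin{enumerate}
\item $\HH^*(Y)$ is a free $H^*_C(Y)$-module on a class $U$ of degree $d$, and
$H^*_c(Y_Z)$ is a free $H^*(Y_Z)$-module on the image of $U$. We define
$w\in H^*_C(Y)$ by $\Sq U=wU$.
\item $\HH^*(A)$ is a free $\FF_2[t]$-module on classes $u,v$ of degrees $d-1,d$,
and $H^*_c(A_Z)$ is a free $H^*(Z)$-module on their images. The restriction
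$\rho$ to $\Phi_1$ satisfies $\rho(u)=t^{k-1}z$ and $\rho(v)=0$.
\item Modulo multiples of classes in $H^{>0}(Y_0)$, the restrictions of $U$ and
$w$ to $Y_0$ are $t^ku_0$ and $(1+t)^k$.
\item $s^*U=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The space $Y$ is properly homotopy equivalent to a $2d$-manifold of the
homotopy type of $F'$. By duality, $H^*_c(Y)$ is free over $H^*(Y)$ on a class of
degree $d$. This class lies in the bottom row of the Serre spectral sequence, so
it extends to $U$. Comparison of spectral sequences gives the claim.

(ii) Likewise $H^*_c(A)$ is free over $H^*(A)=H^*(S^1)$ on a class of degree
$d-1$, which extends to $u$. We have $H^*_C(A)=H^*(\Gamma)$. Let $h\in H^1(\Gamma)$
be given by $h(a_0)=1$ and $h(a_1)=0$, and put $v=hu$. As $h(\gamma)=1$, the
Leray--Hirsch theorem applies. Since $h$ vanishes on $\langle a_1\rangle$, we have
$\rho(v)=0$. By localization $\rho$ is not zero, so $\rho(u)=t^{k-1}z$.

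(iii) The restriction of $U$ is $\sum_jt^{k-j}\alpha_ju_0$ with
$\alpha_j\in H^j(Y_0)$. By localization $t^Nu_0$ is the restriction of a multiple
of $U$ for large $N$, so $\alpha_0=1$. Now compare the terms of degree $k$ along
$Y_0$ in $\Sq U=wU$.

(iv) By (iii) and Proposition~\ref{prop:F}(iv), $s^*U$ restricts to zero on
$\Phi_1$. In the same way it restricts to zero on $\Phi_0$. As $\HH^*(A)$ has no
$t$-torsion, it injects into the cohomology of the fixed set.
\end{proof}

The submodule $\FF_2[t]v=\ker\rho$ is closed under $\Sq$ and under multiplication
by $w$. Applying $\rho$ shows that
\begin{equation}\label{eq:u}
\Sq u\equiv(1+t)^{k-1}u,\qquad wu\equiv(1+t)^ku\pmod v .
\end{equation}

\section{Definition and computation of $\kappa$}

By (i) and (iv) of Lemma~\ref{lem:str} there is an exact sequence
\begin{equation}\label{eq:ses}
0\to\HH^{*-1}(A)\xrightarrow{\ \delta\ }\HH^*(Y,A)\to\HH^*(Y)\to0,
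\end{equation}
and there is a corresponding one over every $Z$. For a lift $U'\in\HH^d(Y,A)$ of
$U$, define the inhomogeneous element $\kappa\in\HH^*(A)$ by
\[
\delta\kappa=\Sq U'+wU' .
\]

\begin{lem}\label{lem:kappa}
For a suitable lift $U'$ we have $\kappa\equiv t^2(1+t)^{k-1}u\pmod v$.
\end{lem}

\begin{proof}
We restrict to the pair $(Y_0,\Phi_1)$, on which $C$ acts trivially. The class
$u_0$ has a unique lift $u'\in H^k_c(Y_0,\Phi_1)$. With $y=\delta z$, of degree
$k+1$, we have
\[
H^*_c(Y_0,\Phi_1)=\FF_2\,y\oplus H^*(Y_0)\,u',
\]
and $H^{>0}(Y_0)$ annihilates $y$. The class $u_0$ has an integral lift which
restricts to twice a generator on $\Phi_1$. The cochain description of the
Bockstein therefore gives
\[
\Sq^1u'=y .
\]
Let $p$ denote the coefficient of $y$. Then $p(\Sq u')=p(\Sq y)=1$. For
$\alpha\in H^{>0}(Y_0)$, the function $p$ vanishes on all multiples of $\alpha$,
and hence on $\Sq(\alpha u')$ by the Cartan formula.

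The restriction of $U'$ has the form
\[
t^ku'+\varepsilon t^{k-1}y+\sum_{j>0}t^{k-j}\alpha_ju',\qquad\varepsilon\in\FF_2 .
\]
Adding $\delta u$ to $U'$ changes $\varepsilon$, so we may assume $\varepsilon=1$.
By Lemma~\ref{lem:str}(iii),
\begin{align*}
p(\Sq U'+wU')&=t^k(1+t)^k+t^{k-1}(1+t)^{k-1}+t^{k-1}(1+t)^k\\
&=t^{k+1}(1+t)^{k-1}.
\end{align*}
Thus $\rho(\kappa)=t^{k+1}(1+t)^{k-1}z=t^2(1+t)^{k-1}\rho(u)$.
\end{proof}

\section{Bundles}

\begin{proof}[Proof of Proposition~\ref{prop:obs}]
Let $E'\to Z$ be a bundle which is fibre homotopy equivalent to
$E=F_Z\times T^n$. The covering $\wt E=\wt F\times\wh Z\times\RR^n\to E$ has group
$\Pi\times\ZZ^n$. Let $\wt E'\to E'$ be the corresponding covering. Put
\[
Y(E')=(\wt E'\times_{\wh Z}\wt E')/(\Pi\times\ZZ^n),
\]
where the group acts diagonally, except that elements outside $G\times\ZZ^n$ also
exchange the two factors. This action is free and proper, so $Y(E')$ is a
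manifold. Define $Y(E)$ in the same way. Since $E$ and $E'$ are compact, the fibre
homotopy equivalence induces a proper homotopy equivalence $Y(E)\to Y(E')$.

Using midpoint and difference coordinates on $\RR^n\times\RR^n$, we identify $Y(E)$
with the total space of $n$ copies of the line bundle of $t$ over $Y_Z\times T^n$.
The product $U''$ of $U$ with the Thom class satisfies $\Sq U''=(1+t)^nwU''$, and
it restricts to $t^nU$ on $Y_Z\times\{0\}$. We transport $U''$ and $w$ to $Y(E')$.

The diagonal $\Delta\cong E'$ is a compact submanifold of $Y(E')$. Its inclusion
is a homotopy equivalence, because the fibres are aspherical. By Poincar\'e
duality,
\[
H^*(Y(E'),Y(E')-\Delta)\longrightarrow H^*_c(Y(E'))
\]
is an isomorphism. So $U''$ has a lift supported on $\Delta$ which satisfies the
same equation. The proper map $Y_Z\to Y(E)\to Y(E')$ takes $A_Z$ into the
complement of $\Delta$, since $\gamma$ acts freely on $\wt E'$. Pulling back, we
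obtain a lift $x\in H^{d+n}_c(Y_Z,A_Z)$ of $t^nU$ with
\[
\Sq x=(1+t)^nwx .
\]
By \eqref{eq:ses} we can write $x=t^nU'+\delta\eta$, where $\eta=\beta u+\beta'v$
with $\beta\in H^n(Z)$ and $\beta'\in H^{n-1}(Z)$. As $\delta$ is injective, the
equation for $x$ becomes
\[
t^n(1+t)^n\kappa+\Sq\eta+(1+t)^nw\eta=0 .
\]
Reduce modulo $H^*(Z)v$ and insert \eqref{eq:u} and Lemma~\ref{lem:kappa}. The
coefficient of $u$ is
\[
t^{n+2}(1+t)^{n+k-1}+(1+t)^{k-1}\Sq\beta+(1+t)^{n+k}\beta=0 .
\]
Division by the unit $(1+t)^{k-1}$ gives \eqref{eq:obs}. For $n=0$ the equation
reads $t\beta=t^2$ with $\beta\in\FF_2$, and its part of degree two is $t^2=0$.
\end{proof}

\chapter{Aspherical fibres}\label{ch:asph}

The results of the three preceding chapters combine as follows.

\begin{thm}\label{thm:asph}
Suppose that $H^2(B;\ZZ)\to H^2(B;\FF_2)$ is not zero, and let $k\ge2$. There is a
map $f\colon M\to B$ of closed smooth manifolds with the following properties.
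\begin{enumerate}
\item The homotopy fibre is homotopy equivalent to a closed aspherical
topological manifold whose fundamental group is an FJ group. Its dimension is
$2k$ if some class in $H^1(B)$ has nonzero square, and $2k+1$ otherwise.
\item $\theta(f)=0$, $\tau(f)=0$, and $M\times D^N\to B$ is homotopic to a smooth
bundle for large $N$.
\item The fibration associated with $f$ is not fibre homotopy equivalent to any
bundle. In particular, $f$ does not fibre.
\end{enumerate}
\end{thm}

\begin{proof}
If $t\in H^1(B)$ has $t^2\ne0$, take $Z=B$ and apply Propositions~\ref{prop:M}
and~\ref{prop:obs}, the latter with $n=0$.

Suppose now that all such squares vanish. Choose a complex line bundle over $B$
whose Chern class has nonzero reduction $c\in H^2(B)$. Let $\wh Z$ be its circle
bundle, on which $C$ acts by $-1$, and put $Z=\wh Z/C$. Then
$H^*(Z)=H^*(B)[t]/(t^2+c)$. Take $f$ from Proposition~\ref{prop:M}. Its homotopy
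fibre is the mapping torus $F_{S^1}$, which is homotopy equivalent to a closed
manifold by the block construction of Chapter~\ref{ch:tot}. This gives (i) and
(ii).

The map
\[
F_Z\times S^1\to Z\times_BF_Z,\qquad([x,z],\lambda)\mapsto([z],[x,\lambda z])
\]
is a double covering over $Z$. So if $F_Z\to B$ were fibre homotopy equivalent to
a bundle, then $F_Z\times S^1\to Z$ would be too. Equation \eqref{eq:obs} with
$n=1$ would give $\beta\in H^1(Z)$ with $\beta^2=0$ and $t^2\beta=t^3$. Write
$\beta=\varepsilon t+\beta_0$ with $\beta_0\in H^1(B)$. Then
$0=\beta^2=\varepsilon c$, so $\varepsilon=0$. But now $t^2\beta=c\beta_0$ lies in
$H^*(B)$, whereas $t^3=ct$ does not.
\end{proof}

\begin{cor}
Let $B$ be a closed aspherical surface. There are closed smooth aspherical
manifolds $M$ with $\Wh(\pi_1M\times\ZZ^j)=0$ for all $j$, and maps $M\to B$ with a
closed aspherical manifold as homotopy fibre, which do not fibre. They exist in
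every even dimension $\ge6$ if $B$ is nonorientable, and in every odd dimension
$\ge7$ if $B$ is orientable.
\end{cor}

\begin{proof}
A surface has a class with nonzero square exactly if it is nonorientable. In both
cases $G\times\pi_1\wh Z$ has index two in $\pi_1M$, so $\pi_1M$ is an FJ group.
\end{proof}

\begin{cor}
The involution of $F$ defines an element of order two in
$\operatorname{Out}(\pi_1F')$. No homeomorphism of $F'$ which induces it has a
square isotopic to the identity.
\end{cor}

\begin{proof}
The element is nontrivial, since it inverts $\gamma$ and $G$ retracts onto
$\langle\gamma\rangle$. Such a homeomorphism would define a bundle over $\RP^2$.
By Proposition~\ref{prop:F}(ii) the group $G$ has trivial centre, so fibrations
with fibre $F$ are determined by their monodromy. Thus $F_{\RP^2}$ would be
equivalent to a bundle, contrary to Proposition~\ref{prop:obs}.
\end{proof}

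\chapter{Products with tori}\label{ch:tori}

In this chapter $b=\dim B\ge2$. We prove matching upper and lower bounds for the
number of circle factors needed to obtain a bundle.

\begin{thm}\label{thm:upper}
Suppose that $f\colon M\to B$ is homotopic to a topological block bundle with
closed connected fibre $N$, where $\dim N\ge5$ and $\Wh(\pi_1N\times\ZZ^j)=0$ for
all $j\ge0$. Then $f\circ\pr\colon M\times T^{b-1}\to B$ is homotopic to a smooth
fibre bundle.
\end{thm}

\begin{thm}\label{thm:lower}
For every $b\ge2$ there is a map $f\colon M\to B$ of closed smooth aspherical
manifolds whose fundamental groups are FJ groups, which satisfies the hypothesis
of Theorem~\ref{thm:upper}, such that $M\times T^n\to B$ does not fibre, even
topologically, for any $n\le b-2$.
\end{thm}

\section{The upper bound}

Let $\MAF(Q)$ be the space of manifold approximate fibrations over $Q$, with total
spaces of a fixed dimension at least five. A map from $B$ to $\MAF(Q)$ is a family
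of these; in particular its total space is a bundle over $B$. Write $\Top^b$ and
$\wt\Top{}^b$ for bounded homeomorphisms and bounded block homeomorphisms. We use
the following known results.
\begin{itemize}
\item[(a)] For $N$ as in Theorem~\ref{thm:upper}, the space
$\wt\Top{}^b(N\times\RR^n)/\Top^b(N\times\RR^n)$ is $n$-connected. Indeed, the
$q$-th homotopy group of the bounded concordance space of $N\times I^p\times\RR^n$
contributes in degree $p+q+1$ \cite{Ha,WW}. For $q<n$ it is the Whitehead group or
a reduced lower $K$-group of $\pi_1N$ \cite{AH}, and so vanishes.
\item[(b)] Over $\RR^n$, bounded and controlled homeomorphisms between manifold
approximate fibrations form equivalent spaces \cite{HTW2}. In particular the
component of $N\times\RR^n$ in $\MAF(\RR^n)$ is $B\Top^b(N\times\RR^n)$, and
boundedly homeomorphic objects lie in the same component.
\item[(c)] The differential $\MAF(T^n)\to\operatorname{Map}(T^n,\MAF(\RR^n))$ is a
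homotopy equivalence \cite{HTW1}. It assigns to $E\to T^n$ the family of its
restrictions over small cubes centred at the points of $T^n$.
\end{itemize}
The total space of the family in (c) is the product of $E$ with an open cube.
Hence (c) remains true if all total spaces are equipped with maps to a fixed
space.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Put $n=b-1$ and $m=\dim N+n$. By (a) and obstruction theory, the bounded block
bundle $M\times\RR^n$ over $B$ is isomorphic to a fibre bundle with structure
group $\Top^b(N\times\RR^n)$. By (b) this comes from a family $V\to B\times\RR^n$
of manifold approximate fibrations. We have a bounded homeomorphism
$V\cong M\times\RR^n$, under which $V\to B$ is homotopic to $f\circ\pr$. Let $\xi$
be the $m$-dimensional microbundle over $M$ that corresponds to the vertical
tangent microbundle of $V$.

By (c) there is a family $E\to B\times T^n$, parametrized by $B$, whose
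differential is homotopic to the family $V$, taken constant in the direction of
$T^n$. Thus $E\to B$ is a bundle. The homotopy provides a map $r\colon E\to V\to M$
such that $f\circ r$ is homotopic to the bundle projection and $r^*\xi$ is the
vertical tangent microbundle.

Now forget the parameter and regard $E\to T^n$ as a single manifold approximate
fibration. Its differential is homotopic to the constant map with value
$V\to\RR^n$. By (b), it is then homotopic to the differential of
$M\times T^n\to T^n$. These homotopies are compatible with the maps to $M$. So (c)
yields a homeomorphism $M\times T^n\cong E$ under which $r$ is homotopic to $\pr$.
This proves the topological statement.

The smooth structures of $M\times T^n$ and $B$ give a stable vector bundle
structure on $\pr^*\xi$. It differs from the pullback of its restriction to
$M\times\{0\}$ by an element of $[M\times T^n/M\times\{0\},\Top/O]$. The homotopy
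groups of $\Top/O$ are finite. Multiplication by a suitable integer on $T^n$
therefore induces zero on the relative cohomology with these coefficients, and an
iterate kills the element. After replacing $E$ by the corresponding finite
covering, we may assume that the stable structure is pulled back from $M$.

We have $\dim M=m+1$, and $\Top(m)/O(m)\to\Top/O$ is $(m+2)$-connected
\cite[Essay V]{KS}. Hence the stable structure comes from a vector bundle
structure on $\xi$ itself. By fibrewise smoothing theory \cite{BuL,KS}, this
makes $E\to B$ a smooth bundle. The resulting smooth structure on $E$ induces the
same stable tangent structure as that of $M\times T^n$, so the two are isotopic
\cite{KS}.
\end{proof}

\begin{cor}
Let $B$ be aspherical, let $\pi_1M$ be a torsion-free FJ group, and let
$f\colon M\to B$ be surjective on $\pi_1$, with $\dim M\ge b+5$. Assume one of the
following.
\begin{enumerate}
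\item The homotopy fibre is homotopy equivalent to a closed aspherical manifold.
\item $\pi_1B$ is hyperbolic and the homotopy fibre is finitely dominated.
\end{enumerate}
Then $M\times T^{b-1}\to B$ is homotopic to a smooth fibre bundle.
\end{cor}

\begin{proof}
The fundamental group of the fibre is a subgroup of $\pi_1M$, so the required
Whitehead groups vanish. In case (i), the fibration is equivalent to a block
bundle by the block Borel conjecture, which holds for FJ groups \cite{HLLR}. The
total space of this block bundle is homeomorphic to $M$ by rigidity. In case (ii),
$f$ is homotopic to a block bundle by \cite[Theorem 0.1 and \S0.5]{FLS2}.
\end{proof}

\section{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
It suffices to treat $n=b-2$. Hyperbolization \cite{DJ} gives a closed smooth
manifold $B$ with a locally CAT(0) metric and a map $\phi\colon B\to\RP^b$ which
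has degree one modulo two and pulls back the stable tangent bundle. Let $t$ denote
the generator of $H^1(\RP^b)$ and also its pullback. Apply
Proposition~\ref{prop:M} with $Z=B$ and $k\ge3$. Then $f$ satisfies the hypothesis
of Theorem~\ref{thm:upper}. The manifold $M$ is aspherical, and $\pi_1M$ contains
$G\times\pi_1\wh B$ with index two, so it is an FJ group.

If $M\times T^n\to B$ fibres, then \eqref{eq:obs} has a solution $\beta\in H^n(B)$.
The Gysin map $\phi_!$ is $\FF_2[t]$-linear and sends $1$ to $1$. It commutes with
$\Sq$, because $\phi$ is stably tangential. So $\phi_!\beta=\varepsilon t^n$ solves
\eqref{eq:obs} in $H^*(\RP^{n+2})$, that is,
\[
\varepsilon t^{n+1}(1+t)^n=t^{n+2}.
\]
Degree $n+1$ gives $\varepsilon=0$. Degree $n+2$ then gives $t^{n+2}=0$, which is
false.
\end{proof}

\chapter{Arbitrary base}\label{ch:all}

If the fibre is allowed to have higher homotopy groups, no hypothesis on the
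cohomology of $B$ is needed. The argument is independent of the previous chapters.
It uses a fibrewise Lefschetz number in the manner of Dold \cite{Do}.

\begin{thm}\label{thm:all}
For every closed connected smooth manifold $B$ of dimension $b\ge2$ there is a map
$f\colon M\to B$ of closed smooth manifolds, with $\dim M\ge6$ and with connected,
homotopy finite homotopy fibre, such that $\theta(f)$ and $\tau(f)$ are defined
and vanish, but $f$ does not fibre, even topologically.
\end{thm}

\section{Construction}

Put $m=2b+1$ and $K=S^1\vee S^b\vee S^m$, and let $\gamma$ generate $\pi_1K$. Alter
the projection $S^{b-1}\times K\to K$ on the top cell by the element
$\gamma\cdot[\iota_b,\iota_m]\in\pi_{m+b-1}(K)$. Together with the projection to
$S^{b-1}$, this defines a fibre homotopy self-equivalence $g$ of $S^{b-1}\times K$.

Let $Q$ be a smooth regular neighbourhood of $K$ in $\RR^N$, with $N$ large. The
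equivalence $g$ is simple, since $\Wh(\ZZ)=\Wh(\ZZ^2)=0$, and $S^{b-1}\times Q$ is
stably parallelizable. So $g$ is homotopic to a diffeomorphism $\psi$ of
$S^{b-1}\times Q$ \cite{Wa}. Write $B=B_0\cup D^b$, and put
\[
V=(B_0\times Q)\cup_\psi(D^b\times Q),\qquad M=\partial V .
\]
After a homotopy on a collar, the two projections fit together to a map $V\to B$.
Let $f$ be its restriction to $M$. The homotopy fibre of $f$ is $\partial Q$, with
fundamental group $\ZZ$. Hence $\theta(f)=0$ and $\tau(f)$ is defined. The sum
formula, applied to the two trivial bundles from which $M$ is glued, gives
$\tau(f)=0$.

\section{A trace}

Let $\wh K$, $\wh V$ and $\wh M$ be the triple cyclic coverings, with deck
transformation $\gamma$. Number the spheres $S^b_i$ and $S^m_i$ of $\wh K$ by
$i\in\ZZ/3$, so that $\gamma$ raises the index by one. Up to homotopy, $\wh V$
differs from $B\times\wh K$ only in the three top cells $c_i=D^b\times e^m_i$. The
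attaching map of $c_i$ is altered by the Whitehead product of $S^b_{i+1}$ and
$S^m_{i+1}$.

In particular, the projection to the triple covering of $S^1\vee S^b$ extends over
$\wh V$. It provides classes $\sigma\in H^1(\wh V)$ and $y_0,y_1,y_2\in H^b(\wh V)$.
Since $m>2b$, the classes dual to the spheres $S^m_i$ extend uniquely to classes
$x_i\in H^m(\wh V)$. Thus $H^*(\wh V)$ is a free $H^*(B)$-module on the eight
classes $1,\sigma,y_i,x_i$. Put $y=y_0+y_1+y_2$, which is invariant under $\gamma$,
and let $\omega$ generate $H^b(B)$.

\begin{lem}\label{lem:trace}
The $H^*(B)$-module $H^*(\wh M)$ is free of rank $16$, and its endomorphism
$\alpha\mapsto y\cdot\gamma^*\alpha$ has trace $\omega$.
\end{lem}

\begin{proof}
Map the complement of the top cells first to $\wh K$, and then to $S^b\vee S^m$ by
folding the $b$-spheres together and retaining only $S^m_j$ of the $m$-spheres.
This extends to a map $\wh V\to S^b\times S^m$ which has degree one on $c_{j-1}$
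and degree zero on the other two top cells. Hence $yx_j=\omega x_{j-1}$.

Put $T_\pm=y\cdot(\gamma^{\pm1})^*$. Since $\gamma^*x_j=x_{j-1}$, we get
$T_+x_j=\omega x_{j-2}$ and $T_-x_j=\omega x_j$. Both operators send $1$ to $y$ and
annihilate $\sigma$ and the $y_i$. So on $H^*(\wh V)$ we have $\tr T_+=0$ and
$\tr T_-=3\omega=\omega$.

For large $N$ the sequence
\[
0\to H^*(\wh V)\to H^*(\wh M)\to H^{*+1}(\wh V,\wh M)\to0
\]
is exact for degree reasons. By Lefschetz duality the third term is the
$H^*(B)$-dual of the first, and $T_+$ acts on it as the adjoint of $T_-$. The
trace of $T_+$ on $H^*(\wh M)$ is therefore $0+\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Suppose that $f$ is homotopic to a bundle projection. Then $\wh M$ is a bundle
$p\colon\wh M\to B$, and $\gamma$ acts on its fibres without fixed points. The
monodromy is trivial, because the fibration is trivial over $B_0$. The cohomology
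of the fibre $\partial\wh Q$ has dimension $16$, so by Lemma~\ref{lem:trace} the
Serre spectral sequence collapses. Hence the K\"unneth formula holds for
$\wh M\times_B\wh M$. The class of the diagonal is $\sum e_i\otimes e_i^\vee$, where
$(e_i)$ and $(e_i^\vee)$ are $H^*(B)$-bases dual with respect to $p_!$. The graph
of $\gamma$ misses the diagonal, so $\sum e_i\cdot\gamma^*e_i^\vee=0$. It follows
that
\[
\tr T_+=\sum p_!\bigl(e_i\cdot y\cdot\gamma^*e_i^\vee\bigr)=0,
\]
which contradicts Lemma~\ref{lem:trace}.
\end{proof}

Together with the theorem of \cite[Chapter 4]{St1}, this determines the range of
the converse.

\begin{thm}
For a closed connected smooth manifold $B$ of positive dimension, the following
are equivalent.
\begin{enumerate}
\item Every $\pi_1$-surjective map $f\colon M\to B$ with $\dim M\ge6$, for which
$\theta(f)$ and $\tau(f)$ are defined and vanish, is homotopic to a smooth fibre
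bundle.
\item Every such map is homotopic to a topological fibre bundle.
\item $B$ is a circle.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (i) implies (ii). Theorem~\ref{thm:all} shows that (ii) implies (iii). The
implication from (iii) to (i) is the theorem of Farrell and Steimle.
\end{proof}

\end{document}
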